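# Backward uniqueness for the heat equation in right-angled cones

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask whether a solution of the heat equation in a cone that vanishes at some time must vanish at all earlier times, when its boundary values are arbitrary.

We prove that it must, in every dimension and for solutions of Gaussian growth, as soon as the opening is at least $90^\circ$. By an example of Escauriaza, this is optimal. The threshold was announced by Gurarii and Matsaev, apparently without a published proof. The available proofs stop at about $95^\circ$ in the plane and $99^\circ$ in higher dimensions.

In a quadrant, we identify the boundary values by duality, using solutions whose flux tracks a prescribed signal. Two transmutations with wave equations then give the result in all dimensions. They also extend it to operators with bounded measurable coefficients in separated variables.

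We conclude with a classification of convex planar domains and some open problems.

## 1. Introduction

This article concerns backward uniqueness for the controlled heat equation

$$
\begin{cases}
y_t-\Delta y=0&\text{in }(0,T)\times\Omega,\\
y=v&\text{on }(0,T)\times\partial\Omega,\\
y(0)=y_0&\text{in }\Omega,
\end{cases}\tag{1}
$$

where $\Omega\subset\mathbb R^d$, $d\ge2$, is a domain, $v$ is the control and $y_0$ is the initial state. The only restriction on the data is that, for some $K>0$,

$$|y(t,x)|\le Ke^{K|x|^2}.\tag{2}$$

We say that *backward uniqueness holds in $\Omega$* if $y(T)=0$ implies $y\equiv0$. In that case no nonzero state can be driven to rest, and the final state determines both $y_0$ and $v$. Our main concern is the family of cones

$$\mathcal C_\theta=\{x\in\mathbb R^d:\ x_1>|x|\cos(\theta/2)\},\qquad 0<\theta<2\pi .$$

The question arises in the control of heat processes in unbounded media [3], [10]. It also arises in regularity theory: backward uniqueness in a half-space, proved with lower order terms in [4], is a main step in the $L^\infty_tL^3_x$ criterion for the Navier–Stokes equations [5].

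Escauriaza showed that backward uniqueness fails for $\theta<\pi/2$ (see [8]). Li and Šverák [8] proved it for $\theta>2\arccos(1/\sqrt3)\approx109.5^\circ$ and proposed $\pi/2$ as the critical angle. Wu and Wang [14] reached about $99^\circ$, and Rüland [11] about $95^\circ$ for $d=2$. Rüland also treated planar openings $\theta>\pi/2$ under the additional assumption $y_0=0$. The three angle bounds rest on Carleman inequalities and allow arbitrary bounded lower order terms, which we do not treat. They are nevertheless the best proved bounds we know of for (1) itself.

According to [8], Gurarii and Matsaev [6] stated that $\theta\ge\pi/2$ is the exact condition for (1). Both [8] and [11] report that no proof seems to exist in print. We prove this statement, including the endpoint, and extend it to variable coefficients.

Our method is related to the work of Bárcena-Petisco and Zuazua [1] on tracking controllability. As in that work, prescribing a flux is dual to identifying a boundary source; tracking solutions can be written as the flatness series of [7]; and sidewise waves can be transmuted into information on the heat equation.

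First, in Section 2, we reduce the problem in a quadrant to a duality identity for the boundary values.

Second, in Section 3, we insert in this identity a product of two one-dimensional tracking solutions with nearly reciprocal fluxes. The Phragmén–Lindelöf principle, used on the half-line in [3], then gives backward uniqueness in the quadrant.

Third, in Section 4, we transfer the result to $\mathcal C_{\pi/2}$ in any dimension. The operator may have time-independent measurable coefficients in separated variables, including a discontinuous transversal conductivity.

Section 5 shows that the right angle is optimal and classifies convex planar domains. Section 6 lists open problems.

Throughout, $C$ and $c$ are positive constants whose values may vary.

## 2. Framework for backward uniqueness

A solution with $y(T)=0$ remains a solution when extended by zero for $t>T$. We therefore call *null trajectory in $\Omega$* any solution in $(0,\infty)\times\Omega$ that satisfies (2) and vanishes for large $t$. Its *extinction time* is

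$$T_*=\inf\{T>0:\ y=0\text{ in }(T,\infty)\times\Omega\}.$$

Backward uniqueness means that $T_*=0$ for every null trajectory. In this section and the next, the domain is $Q=(0,\infty)^2$.

### 2.1. Reduction to decaying solutions

We work with functions $u\in C^\infty([0,1]\times\overline Q)$ such that

$$u_t+\Delta u=0,\qquad u(0)=0,\qquad |u|+|\nabla u|+|D^2u|\le Ce^{-c|x|^2}.\tag{3}$$

Recall the Appell transform: if $y$ solves the heat equation in two space dimensions, so does $t^{-1}e^{-|x|^2/(4t)}y(-1/t,x/t)$.

**Lemma 2.1 (Gaussian decay).** *If there is a nonzero null trajectory in $Q$, then there is a solution of (3) that does not vanish identically in $(0,1/2)\times Q$.*

*Proof.* Let $y$ have extinction time $T_*>0$, and put $\tilde y(t,x)=y(t,x+(1,1))$. By interior estimates, $\tilde y$ and its first two spatial derivatives are bounded by $K'e^{K'|x|^2}$ in $[T_*/2,\infty)\times\overline Q$, for some $K'$.

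Take $n>1+8K'$ with $1/(n(n-1))\le T_*/2$, and set

$$u(t,x)=\frac1m\,e^{-|x|^2/(4m)}\,\tilde y\Big(T_*+\frac1n-\frac1m,\ \frac xm\Big),\qquad m=n-t.$$

This is an Appell transform with time reversed, so $u_t+\Delta u=0$. Moreover $u(0)=0$. The bound in (3) follows from $K'/m^2\le1/(8m)$.

If $u$ vanished for $t<1/2$, then $y(t)$ would vanish in $Q+(1,1)$ for $t$ in a left neighbourhood of $T_*$. By analyticity in $x$ it would vanish in $Q$, contradicting the definition of $T_*$. ∎

### 2.2. Duality with flux tracking

**Proposition 2.2 (Duality).** *Let $u$ satisfy (3). Let $\Phi$ be a smooth solution of $\Phi_t=\Delta\Phi$ in $[0,1]\times\overline Q$, vanishing on $\partial Q$. Assume that $\Phi$ and its derivatives grow at most polynomially. Then*

$$
\int_0^1\!\!\int_0^\infty (u\,\partial_2\Phi)(t,r,0)\,dr\,dt+\int_0^1\!\!\int_0^\infty (u\,\partial_1\Phi)(t,0,r)\,dr\,dt=-\int_Q u(1)\Phi(1)\,dx.\tag{4}
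$$

*Proof.* Green's formula gives

$$\frac{d}{dt}\int_Qu\Phi=\int_Q(u\Delta\Phi-\Phi\Delta u)=\int_{\partial Q}u\,\partial_\nu\Phi .$$

Integrate over $(0,1)$ and use $u(0)=0$. ∎

Thus the boundary values of $u$ can be tested against any flux that $\Phi$ tracks. The difficulty is to separate the contributions of the two sides.

## 3. Backward uniqueness in a quadrant

**Theorem 3.1 (The quadrant).** *Every null trajectory of the heat equation in $Q$ is zero.*

We construct test functions depending holomorphically on a parameter $\zeta$. The first term in (4) turns out to be almost constant on a very large disc. As $\zeta$ moves inside that disc, the corresponding flux is switched off on a prescribed time interval. Comparing two values of $\zeta$ then identifies $u$ on one side of $Q$.

### 3.1. Preliminaries

For $q,x\ge0$, put $S(q,x)=\sin(\sqrt q\,x)/\sqrt q$, with $S(0,x)=x$. Then

$$|S(q,x)|\le\min\{x,q^{-1/2}\}.\tag{5}$$

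We fix a parameter $M\ge1$, which will later tend to infinity.

**Lemma 3.2 (Tracking of doubly exponential signals).** *For $q\ge0$ and $\zeta\in\mathbb C$, the function*

$$\phi_{q,\zeta}(t,x)=\sum_{j\ge0}\frac{\zeta^j}{j!}\,e^{-(q+jM)t}\,S(q+jM,x),\qquad t,x\ge0,$$

*is entire in $\zeta$ and solves $\phi_t=\phi_{xx}$. Its derivatives grow at most linearly in $x$, and*

$$\phi_{q,\zeta}(t,0)=0,\qquad \partial_x\phi_{q,\zeta}(t,0)=e^{-qt}\exp(\zeta e^{-Mt}),\qquad |\phi_{q,\zeta}(t,x)|\le x\exp(|\zeta|e^{-Mt}).$$

*Proof.* Each term solves the heat equation. The series can be differentiated termwise, because $\sum_j|\zeta|^j(q+jM)^k/j!<\infty$ for every $k$. The remaining claims follow from $\partial_xS(q,0)=1$ and (5). ∎

If $w$ denotes the flux above, expanding the sines shows that $\phi_{q,\zeta}$ is the flatness series of [1], [7]:

$$\sum_{i\ge0}\frac{x^{2i+1}}{(2i+1)!}\,w^{(i)}(t).\tag{6}$$

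These signals are chosen because they are cheap to track: for $\zeta>0$ the state is bounded by $x\,w(t)$.

Now fix $q>0$ and define

$$\Phi_\zeta(t,x)=\phi_{q,\zeta}(t,x_1)\,\phi_{0,-\zeta}(t,x_2).$$

This function is admissible in Proposition 2.2. By Lemma 3.2, for $t\in[0,1]$,

$$
\begin{aligned}
|\partial_2\Phi_\zeta(t,r,0)|&\le r\,e^{|\zeta|-\operatorname{Re}\zeta},\\
|\partial_1\Phi_\zeta(t,0,r)|&\le r\,e^{|\zeta|+\operatorname{Re}\zeta},\\
|\Phi_\zeta(1,x)|&\le x_1x_2\exp(2e^{-M}|\zeta|).
\end{aligned}\tag{7}
$$

**Lemma 3.3 (Approximate tracking of a step).** *We have $\partial_2\Phi_0(t,r,0)=e^{-qt}S(q,r)$. If $\tau\in(0,1)$ and $\zeta_M=e^{M\tau}$, then, for $t\ne\tau$,*

$$\lim_{M\to\infty}\partial_2\Phi_{\zeta_M}(t,r,0)=\mathbf 1_{\{t>\tau\}}\,e^{-qt}S(q,r).$$

*Proof.* With $\mu=\zeta e^{-Mt}$,

$$\partial_2\Phi_\zeta(t,r,0)=e^{-qt}e^{-\mu}\sum_{j\ge0}\frac{\mu^j}{j!}S(q+jM,r).$$

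Taking $\zeta=0$ gives the first claim. For $\mu>0$, the terms with $j\ge1$ contribute at most $M^{-1/2}$ in total, by (5). For $\zeta=\zeta_M$ we have $\mu=e^{M(\tau-t)}$. Hence $e^{-\mu}$ tends to $0$ if $t<\tau$ and to $1$ if $t>\tau$. ∎

### 3.2. Upper bounds for a class of entire functions

We use the Phragmén–Lindelöf principle in the following form [2, Section 1.4]. If an entire function of exponential type is bounded by $1$ on the sides of a sector of opening less than $\pi$, then it is bounded by $1$ in that sector.

**Lemma 3.4 (Small exponential type).** *Let $0<\eta\le1$ and $C_0>0$. Let $A$ be an entire function such that*

$$|A(\zeta)|\le C_0e^{|\zeta|-\operatorname{Re}\zeta}\quad(\zeta\in\mathbb C),\qquad |A(-\rho)|\le C_0e^{\eta^2\rho}\quad(\rho\ge0).$$

*Then $|A(\zeta)|\le C_0e^{3\eta|\zeta|}$ in $\mathbb C$, and*

$$|A(\zeta)-A(0)|\le2e^3C_0\,\eta|\zeta|\qquad\text{for }|\zeta|\le1/\eta.\tag{8}$$

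*Proof.* We may take $C_0=1$. In the sector $\eta\le\arg\zeta\le\pi$, consider

$$G(\zeta)=A(\zeta)\exp(\eta^2\zeta+2i\eta\zeta).$$

On the negative axis, $|G|\le1$. On the ray $\zeta=\rho e^{i\eta}$,

$$\log|G(\zeta)|\le\rho\,(1-\cos\eta+\eta^2\cos\eta-2\eta\sin\eta)\le0,$$

because $1-\cos\eta\le\eta^2/2$ and $\sin\eta\ge3\eta/4$. The opening is $\pi-\eta<\pi$, so $|G|\le1$ in the sector. Hence $|A(\zeta)|\le e^{3\eta|\zeta|}$ there.

The conjugate sector is treated by applying this to $\overline{A(\bar\zeta)}$. For $|\arg\zeta|\le\eta$, the first hypothesis gives $|A(\zeta)|\le e^{\eta^2|\zeta|/2}$.

Finally, (8) is the Schwarz lemma for $A-A(0)$ in the disc of radius $1/\eta$. ∎

### 3.3. End of the proof of Theorem 3.1

By Lemma 2.1, it is enough to show that every solution of (3) vanishes for $t<1/2$.

*Step 1: Separation of the two sides.* Define the entire function

$$A_M(\zeta)=\int_0^1\!\!\int_0^\infty u(t,r,0)\,\partial_2\Phi_\zeta(t,r,0)\,dr\,dt$$

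and the constant, independent of $M$,

$$C_0=1+\int_0^1\!\!\int_0^\infty r\big(|u(t,r,0)|+|u(t,0,r)|\big)\,dr\,dt+\int_Qx_1x_2|u(1,x)|\,dx.$$

The first line of (7) gives $|A_M(\zeta)|\le C_0e^{|\zeta|-\operatorname{Re}\zeta}$. For $\zeta=-\rho\le0$ we have $|\zeta|+\operatorname{Re}\zeta=0$. Thus (4) and the other two lines of (7) give

$$|A_M(-\rho)|\le C_0\exp(2e^{-M}\rho).$$

Lemma 3.4 therefore applies with $\eta=\sqrt2\,e^{-M/2}$. Fix $\tau\in(0,1/2)$. Since $\eta e^{M\tau}\to0$, (8) yields

$$\lim_{M\to\infty}\big(A_M(0)-A_M(e^{M\tau})\big)=0.\tag{9}$$

*Step 2: Identification of the boundary values.* For $\zeta\ge0$, (7) gives $|\partial_2\Phi_\zeta(t,r,0)|\le r$. By Lemma 3.3 and dominated convergence, (9) becomes

$$\int_0^\tau e^{-qt}\int_0^\infty u(t,r,0)\,S(q,r)\,dr\,dt=0 .$$

This holds for all $\tau\in(0,1/2)$ and $q>0$. Differentiating in $\tau$, we see that the sine transform of $u(\tau,\cdot,0)$ is zero. Hence $u(t,r,0)=0$ for $t<1/2$ and $r>0$.

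For every $h>0$, the translate $u(t,x_1,x_2+h)$ also satisfies (3). Therefore $u=0$ in $(0,1/2)\times Q$. ∎

## 4. Transmutation for backward uniqueness

Write $x=(x_1,x')$, so that $\mathcal C_{\pi/2}=\{x_1>|x'|\}$. We consider the equation

$$y_t=L_1y+L_2y,\tag{10}$$

where

$$L_1=\partial_1^2-b_1(x_1)\partial_1-c_1(x_1),\qquad L_2=\operatorname{div}_{x'}\big(a(x')\nabla_{x'}\big)-b_2(x')\cdot\nabla_{x'}-c_2(x').$$

All coefficients are real, bounded and measurable. The matrix $a$ is symmetric, with $a_0I\le a\le I$ for some $a_0>0$. Null trajectories are defined as in Section 2, solutions being weak solutions with $\nabla y\in L^2_{\rm loc}$.

**Theorem 4.1 (Right-angled cones).** *For every $d\ge2$, every null trajectory of (10) in $\mathcal C_{\pi/2}$ is zero.*

We pair $y$ with two waves. The first replaces $L_2$ by a second derivative in one variable, and the second does the same for $L_1$. Finite speed of propagation preserves the right angle in both steps, so that Theorem 3.1 applies. Only the first wave is needed when $b_1=c_1=0$.

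### 4.1. Transversal waves

We realize $-L_2$ in $L^2(\mathbb R^{d-1})$ through the form

$$\mathfrak a(f,g)=\int a\nabla f\cdot\nabla g+(b_2\cdot\nabla f+c_2f)\,g,\qquad f,g\in H^1.$$

Its adjoint is associated with the transposed form. Thus $D(L_2^*)$ embeds continuously in $H^1$, and $\mathfrak a(g,Z)=-\langle g,L_2^*Z\rangle$ for $g\in H^1$ and $Z\in D(L_2^*)$. We write $B_h$ for the ball of radius $h$ centred at the origin.

**Lemma 4.2 (Localized waves).** *Let $h>0$ and $f\in C_c^\infty(B_h)$. Then $f$ is the weak $L^2$ limit of a sequence of values $Z(0)$, where each $Z\in C^\infty(\mathbb R;D(L_2^*))$ satisfies*

$$Z_{ss}=L_2^*Z,\qquad \operatorname{supp}Z(s)\subset\overline B_{h+|s|},\qquad \|Z(s)\|_{L^2}\le Ce^{C|s|}.\tag{11}$$

*Proof.* The equation $W_{ss}=L_2W$ generates a strongly continuous group in $H^1\times L^2$, since the lower order terms are a bounded perturbation.

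Its speed of propagation is at most $1$. Indeed, $a\le I$ gives

$$2|W_s|\,|a\nabla W|\le W_s^2+a\nabla W\cdot\nabla W .$$

So, for a bounded Lipschitz weight $\omega\ge0$ with $\omega_s+|\nabla\omega|\le0$, the energy $E=\int\omega\,(W_s^2+a\nabla W\cdot\nabla W+W^2)$ satisfies $E'\le CE$.

Let $\Sigma(s)g$ be the solution with initial data $(0,g)$. As an operator in $L^2$, $\Sigma(s)$ is strongly $C^1$ and exponentially bounded, with $\Sigma'(0)=I$. For $g\in D(L_2)$ we have $\Sigma''(s)g=\Sigma(s)L_2g$. Given a mollifier $\rho$, set

$$Z(s)=\int\rho'(s-\sigma)\,\Sigma(\sigma)^*f\,d\sigma .$$

Then $Z$ is smooth with values in $L^2$ and exponentially bounded. Moreover $\langle Z_{ss},g\rangle=\langle Z,L_2g\rangle$ for $g\in D(L_2)$. Hence $Z(s)\in D(L_2^*)$ and $Z_{ss}=L_2^*Z$, and the same holds for all $s$-derivatives of $Z$.

By finite speed, $\langle\Sigma(\sigma)g,f\rangle=0$ when the supports of $f$ and $g$ are more than $|\sigma|$ apart. This gives the support condition when $\rho$ has small support. Finally,

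$$\langle Z(0),g\rangle=\int\rho(-\sigma)\langle f,\Sigma'(\sigma)g\rangle\,d\sigma\longrightarrow\langle f,g\rangle$$

as $\rho$ tends to the Dirac mass. ∎

### 4.2. Sidewise waves

In the axial direction we need a wave that vanishes behind its front. We obtain it by prescribing its flux at one point and solving in the $x_1$ direction, as in [1], [12]. The construction is a form of the classical Sturm–Liouville transformation operators [9].

The formal adjoint of $L_1$ is $L_1^*\varphi=(\varphi'+b_1\varphi)'-c_1\varphi$. Fix $r>0$. For $k\in\mathbb C$ and $x\ge r$, let $\varphi=\varphi_r(x,k)$ be defined by

$$\varphi'=\psi-b_1\varphi,\qquad \psi'=(c_1-k^2)\varphi,\qquad (\varphi,\psi)|_{x=r}=(0,1).\tag{12}$$

Then $L_1^*\varphi=-k^2\varphi$, and $\varphi$ is even and entire in $k$. Moreover,

$$(1+|k|)|\varphi|+|\psi|\le Ce^{(C+|\operatorname{Im}k|)(x-r)}.\tag{13}$$

For $|k|\le1$ this is Gronwall's lemma. For $|k|\ge1$, apply that lemma to $p_\pm=\psi\pm ik\varphi$, which satisfy $p_\pm'=\pm ikp_\pm+(c_1\mp ikb_1)\varphi$ and $2|k\varphi|\le|p_+|+|p_-|$.

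For $g\in C_c^\infty(-\infty,0)$, define

$$z_{r,g}(\sigma,x)=\frac1{2\pi}\int_{\mathbb R}\hat g(k)\,e^{ik\sigma}\varphi_r(x,k)\,dk,\qquad x\ge r.$$

This function vanishes at $x=r$, where its flux is $g(\sigma)$.

**Lemma 4.3 (Sidewise waves).**

*(i) The function $z=z_{r,g}$ solves $z_{\sigma\sigma}=L_1^*z$ and vanishes for $x\le r+\sigma$. The functions $z$, $z_x$ and their $\sigma$-derivatives are $O(e^{Cx})$, uniformly in $\sigma$.*

*(ii) Let $v$ be continuous on $(h,\infty)$, where $h>0$, with $|v(x)|\le Ce^{-x^2/2}$. Suppose that*

$$\int_r^\infty v(x)\,z_{r,g}(0,x)\,dx=0$$

*for all $r>h$ and all $g\in C_c^\infty(-\infty,0)$. Then $v=0$.*

*Proof.* (i) The equation and the bounds follow from (12) and (13). By (13) and the Paley–Wiener theorem, $z(\cdot,x)$ is supported in $\operatorname{supp}g+[r-x,x-r]$, which lies in $(-\infty,x-r)$.

(ii) Put $G_r(k)=\int_r^\infty v(x)\varphi_r(x,k)\,dx$ for real $k$. By (13), this function is continuous and tends to zero at infinity. It is also even.

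The hypothesis reads $\int\hat g\,G_r\,dk=0$. So the Fourier transform of $G_r$ vanishes on a half-line and, by parity, is supported at the origin. Thus $G_r$ is a polynomial, and therefore $G_r=0$.

Let $R(x)$ be a fundamental matrix of (12) for $k=0$. Define the row vector

$$(m_1,m_2)(r)=\int_r^\infty v(x)\,(1,0)\,R(x)R(r)^{-1}\,dx .$$

Then $m_2(r)=G_r(0)=0$ for all $r>h$. Differentiation gives, almost everywhere,

$$m_2'=-m_1,\qquad m_1'=-v+b_1m_1-c_1m_2 .$$

Hence $m_1=0$, and then $v=0$. ∎

These waves have unbounded support. To integrate against them we use the following known estimate, which goes back to [4], [5].

**Lemma 4.4 (Interior decay; [8, Lemma 2.2 of the arXiv version]).** *Let $R>2$. Suppose that*

$$|u_t+\Delta u|\le\Lambda(|\nabla u|+|u|)\quad\text{and}\quad|u|<m\qquad\text{in }(0,T)\times B_R,$$

*and that $u(0)=0$ in $B_R$. Then $|u(t,0)|\le Cme^{-\beta R^2/t}$ for $0<t<\gamma$. The constants $C,\beta,\gamma>0$ do not depend on $R$, $m$ or $u$.*

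### 4.3. End of the proof of Theorem 4.1

*Step 1: Reduction to the plane.* Let $y$ be a null trajectory. Fix $h>0$ and a wave $Z$ as in Lemma 4.2. In the right-angled sector $P=\{(x_1,s):x_1>|s|+h\}$, define

$$V(t,x_1,s)=\int y(t,x_1,x')\,Z(s,x')\,dx'.$$

By (11), only values of $y$ inside the cone are involved. We have $|V|\le Ce^{Cx_1^2}$ and $\nabla V\in L^2_{\rm loc}$, and $V$ vanishes for large $t$.

For $\chi\in C_c^\infty((0,\infty)\times P)$, the function

$$\Psi(t,x)=\int\chi(t,x_1,s)Z(s,x')\,ds$$

belongs to $H^1$ and has compact support in $(0,\infty)\times\mathcal C_{\pi/2}$. It satisfies $L_2^*\Psi=\int\chi_{ss}Z\,ds$. Testing (10) with $\Psi$ therefore shows that

$$V_t=L_1V+V_{ss}\qquad\text{in }(0,\infty)\times P.\tag{14}$$

By interior parabolic regularity, $V$ is a continuous strong solution.

We claim that $V=0$. In Steps 2 and 3 we suppose, for contradiction, that its extinction time $T_*$ is positive.

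*Step 2: Decay in the axial direction.* Let $(x_1,s)\in P$ and $R=(x_1-|s|-h)/2$. The disc of radius $R$ about this point lies in $P$, and $|V|\le Ce^{C(R^2+s^2)}$ on it. If $R>2$, Lemma 4.4 gives

$$|V(t,x_1,s)|\le C\exp\Big(C(R^2+s^2)-\frac{\beta R^2}{T_*-t}\Big),\qquad T_*-\gamma<t<T_*.$$

Choose $T_1\in(0,T_*)$ close to $T_*$. Then $|V|\le Ce^{Cs^2-4R^2}$ for $t>T_1$, and this bound is trivial when $R\le2$. Since $4R^2\ge x_1^2/2-(|s|+h)^2$, we obtain

$$|V(t,x_1,s)|\le Ce^{Cs^2-x_1^2/2}\qquad\text{in }(T_1,\infty)\times P.\tag{15}$$

*Step 3: Reduction to constant coefficients.* Let $r>h$ and $z=z_{r,g}$. For $t>T_1$ and $\sigma\ge|s|$, set

$$U(t,\sigma,s)=\int_{r+\sigma}^\infty V(t,x_1,s)\,z(\sigma,x_1)\,dx_1 .$$

By (15) and Lemma 4.3(i), $U$ is continuous and $|U|\le Ce^{Cs^2}$. It vanishes for $t\ge T_*$.

Let $\chi$ be a test function in $\{t>T_1,\ \sigma>|s|\}$, and put

$$\Psi(t,x_1,s)=\int\chi(t,\sigma,s)\,z(\sigma,x_1)\,d\sigma .$$

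This function vanishes for $r\le x_1\le r+|s|$ and near $x_1=r$. We extend it by zero for $x_1<r$. It satisfies $L_1^*\Psi=\int\chi_{\sigma\sigma}z\,d\sigma$.

Test (14) with $\Psi$ multiplied by a cutoff at large $x_1$. The terms created by the cutoff involve only $V\Psi$ and $V\partial_1\Psi$, so they disappear in the limit by (15). We get

$$0=\int V\,(\Psi_t+L_1^*\Psi+\Psi_{ss})=\int U\,(\chi_t+\chi_{\sigma\sigma}+\chi_{ss}).$$

Thus, after a shift in time, $U$ is a null trajectory of the heat equation in the quadrant $\{\sigma>|s|\}$. By Theorem 3.1, $U=0$.

In particular $U(t,0,0)=0$ for all $r$ and $g$. Lemma 4.3(ii) gives $V(t,x_1,0)=0$ for $t>T_1$ and $x_1>h$.

For any $s_0$, the translate $V(t,x_1,s+s_0)$ satisfies (14) and (15), with $h+|s_0|$ in place of $h$ and the same $T_1$. Hence $V=0$ in $(T_1,\infty)\times P$. This contradicts $T_1<T_*$ and proves the claim.

*Step 4: Return to the cone.* We have shown that

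$$\int y(t,x_1,x')Z(0,x')\,dx'=0\qquad\text{for almost all }t>0,\ x_1>h.$$

By Lemma 4.2, $Z(0)$ may be replaced by any $f\in C_c^\infty(B_h)$. So $y=0$ in the cylinder $\{x_1>h,\ |x'|<h\}$. These cylinders cover $\mathcal C_{\pi/2}$ as $h$ varies. ∎

## 5. The critical angle

We return to the constant coefficient equation.

**Theorem 5.1 (Cones and convex domains).**

*(i) For every $d\ge2$, backward uniqueness for (1) holds in $\mathcal C_\theta$ if and only if $\theta\ge\pi/2$.*

*(ii) It holds in a convex domain $\Omega\subset\mathbb R^2$ if and only if $\Omega$ contains a right-angled sector.*

*Whenever it fails in (i) or (ii), it fails for a bounded solution.*

The negative parts rest on Escauriaza's construction [8]. We give a logarithmic variant of it, which also shows that an opening merely tending to $\pi/2$ is not enough.

**Lemma 5.2 (Domains with almost right angle).** *Let $\kappa>\pi/8$ and $T>0$. For large $R$, the domain*

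$$\Omega_\kappa=\Big\{re^{i\omega}:\ r>R,\ |\omega|<\frac\pi4-\frac{\kappa}{\log r}\Big\}$$

*carries a bounded null trajectory with extinction time $T$.*

*Proof.* Put $\delta=\kappa-\pi/8$. For $w=re^{i\omega}\in\Omega_\kappa$ and large $R$,

$$\operatorname{Re}(w^2\log w)=r^2(\log r\,\cos2\omega-\omega\sin2\omega)\ge r^2\Big(\log r\,\sin\frac{2\kappa}{\log r}-\frac\pi4\Big)\ge\delta r^2 .$$

So the nonzero harmonic function $H(w)=\operatorname{Re}\exp\big(-w^2\log w/(\delta T)\big)$ satisfies $|H(w)|\le e^{-|w|^2/T}$.

Dilations of ratio at least $1$ map $\Omega_\kappa$ into itself. By the Appell transform,

$$y(t,x)=\tau^{-1}e^{|x|^2/(4\tau)}H(Tx/\tau),\qquad \tau=T-t,$$

solves the heat equation in $(0,T)\times\Omega_\kappa$. It satisfies $|y|\le\tau^{-1}e^{-3R^2/(4\tau)}$. Hence it is bounded and tends uniformly to zero as $t\to T$. ∎

*Proof of Theorem 5.1.* Suppose the domain contains a congruent copy of $\mathcal C_{\pi/2}$. A null trajectory vanishes in that copy by Theorem 4.1, and then everywhere by analyticity in $x$.

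If $\theta<\pi/2$, a translate of $\mathcal C_\theta$ lies in $\Omega_\kappa\times\mathbb R^{d-2}$. The solution of Lemma 5.2, taken constant in the remaining variables, restricts to a nonzero null trajectory there. This proves (i).

For (ii), suppose that $\Omega$ contains no right-angled sector. Let $\mathcal R$ be the recession cone of $\overline\Omega$. Since $\Omega+\mathcal R\subset\Omega$, there are two cases.

If $\mathcal R$ is a line, then $\Omega$ is a strip. Take a nonzero signal $w$ of Gevrey order in $(1,2)$, compactly supported in $(0,T)$. The series (6) converges to a solution that is bounded for bounded $x$ [7]. This is a nonzero null trajectory in the strip.

Otherwise, $\mathcal R\setminus\{0\}$ lies in an open sector of opening less than $\pi/2$. Let $n$ be the outer normal to either of its sides. Then $n\cdot x$ is bounded above on $\Omega$: if not, we would obtain a unit vector $e\in\mathcal R$ with $n\cdot e\ge0$. Thus $\Omega$ lies in a translate of that sector, and the example from (i) applies. ∎

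**Remark 5.3.** The condition $a\le I$ in Theorem 4.1 is sharp. For $a=\lambda I$ with $\lambda>1$ and no lower order terms, rescaling $x'$ turns (10) into the heat equation in a cone of opening less than $\pi/2$.

## 6. Open problems

- **General stationary coefficients.** Section 4 uses that the coefficients are independent of time and have separated variables. Does backward uniqueness hold in every planar sector of opening greater than $\pi/2$ for an arbitrary bounded potential $c(x)$?

- **Non-convex planar domains.** We do not know whether it holds in $\Omega_\kappa$ for $0<\kappa\le\pi/8$. By [13], the mean exit time of Brownian motion from a sector is infinite exactly when the opening is at least $\pi/2$. One may ask whether infinite mean exit time characterizes backward uniqueness among simply connected planar domains.

- **Non-circular cones.** The octant of $\mathbb R^3$ contains no circular cone of opening $\pi/2$ and lies in no wedge of smaller dihedral angle. Our results do not decide this case.

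- **Small final states.** It would be useful to replace $y(T)=0$ by decay faster than every Gaussian, and to find the optimal modulus of stability at $\theta=\pi/2$.

## 7. Conclusions

The critical opening for backward uniqueness of the constant coefficient heat equation is $\pi/2$ in every dimension $d\ge2$, and uniqueness holds at the critical value. In such a cone, no control keeping the solution in the class (2) can bring a nonzero state to rest.

In the quadrant this follows from duality and an explicit family of tracking solutions. Transmutation with transversal and sidewise waves carries the result to higher dimensions and to rough coefficients in separated variables.
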